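\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\DD}{\mathfrak{D}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}

\begin{document}
\title{The rate of synchronization of ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We run two asymmetric simple exclusion processes (ASEPs) on $\Z$ with the same Poisson clocks and ask how fast they come to agree. For independent stationary initial data, we prove that the density of discrepancies is asymptotic to $t^{-1/3}$ times a constant, which we express through the directed landscape. The same holds, with another constant, for periodic against stationary initial data. Both results come from a general theorem: whenever two initial conditions converge under KPZ scaling, the discrepancies of each sign converge to the positive and negative variation of the difference of two KPZ fixed points.
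\end{abstract}

\section{Introduction}
We consider the asymmetric simple exclusion process (ASEP) on $\Z$. Each site holds at most one particle. Particles attempt jumps to the right neighbour at rate $p\in(1/2,1]$ and to the left neighbour at rate $q=1-p$, and jumps onto occupied sites are suppressed. The Bernoulli product measures $\nu_\rho$ on $\{0,1\}^\Z$ are stationary. Throughout we fix $\rho\in(0,1)$ and set
\[
\gamma=p-q,\qquad \chi=\rho(1-\rho).
\]

Let $\eta_t,\eta'_t$ be two ASEPs under the basic coupling, which means that they use the same jump attempts. A site $x$ holds a \emph{positive discrepancy} if $\eta_t(x)>\eta_t'(x)$, and a \emph{negative discrepancy} if $\eta_t(x)<\eta'_t(x)$. Discrepancies are never created, and those of opposite sign annihilate in pairs. We study their density
\[
\delta(t)=\lim_{k\to\infty}\frac1k\sum_{x=1}^k\Pb\big(\eta_t(x)\neq\eta'_t(x)\big).
\]
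This is the quantity which coupling proofs of convergence to equilibrium have to control. If the pair is translation invariant and $\eta_0'\sim\nu_\rho$, then $k\delta(t)$ bounds the total variation distance of $\eta_t$ to equilibrium on any $k$ sites. The following is classical.

\begin{thm}[Consequence of \cite{Lig76}]\label{old}
If $\eta_0,\eta'_0$ are independent with law $\nu_\rho$, then $\lim_{t\to\infty}\delta(t)=0$.
\end{thm}

The proof is by compactness and gives no rate. In this paper we determine the exact asymptotics of $\delta(t)$. Let $\LL$ be the directed landscape \cite{DOV22}. The KPZ fixed point \cite{MQR21} started from $f$ is
\[
\hh^f_s(x)=\sup_{y\in\R}\{f(y)+\LL(y,0;x,s)\},\qquad \hh^f:=\hh^f_1 .
\]
For a pair $(f,f')$ independent of $\LL$ we set
\[
\kappa(f,f')=\tfrac12\,\E\big[\mathrm{TV}_{[0,1]}(\hh^f-\hh^{f'})\big].
\]
Here $\mathrm{TV}_{[0,1]}$ is the total variation of a function on $[0,1]$, and both fixed points use the same $\LL$. Let $B,B'$ be independent two-sided Brownian motions with variance $2|x|$.

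\begin{thm}\label{stat}
If $\eta_0,\eta_0'$ are independent with law $\nu_\rho$, then
\[
\lim_{t\to\infty}t^{1/3}\delta(t)=(\chi/\gamma)^{1/3}\,\kappa(B,B'),\qquad 0<\kappa(B,B')<\infty .
\]
\end{thm}

The number $\kappa(B,B')$ depends neither on $p$ nor on $\rho$. We have no closed formula for it. Next we consider periodic initial data.

\begin{thm}\label{flat}
Let $\eta_0$ be a periodic configuration of density $\rho$. If $\eta_0'\sim\nu_\rho$, then
\[
\lim_{t\to\infty}t^{1/3}\delta(t)=(\chi/\gamma)^{1/3}\,\kappa(0,B),\qquad 0<\kappa(0,B)<\infty .
\]
If instead $\eta'_0$ is also periodic of density $\rho$, then $t^{1/3}\delta(t)\to0$.
\end{thm}

Both results are cases of Theorem \ref{general}, which covers all translation invariant pairs satisfying an invariance principle and a fourth moment bound. Finally, we show that the two signs segregate on the length scale $t^{2/3}$.

\begin{thm}\label{seg}
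In the setting of Theorem \ref{stat}, let $w=w(t)$ be positive integers. Then
\[
\lim_{t\to\infty}\frac{\E\big|\sum_{x=1}^w(\eta_t(x)-\eta'_t(x))\big|}{\E\sum_{x=1}^w|\eta_t(x)-\eta'_t(x)|}
=\begin{cases}1&\text{if }wt^{-2/3}\to0,\\ 0&\text{if }wt^{-2/3}\to\infty.\end{cases}
\]
\end{thm}

In Section \ref{secapp} we deduce these three theorems from Theorem \ref{main} below and a tail bound.

\subsection{Main abstract Theorem}
A \emph{height function} of a configuration $\eta$ is a map $h:\Z\to\Z$ with $h(x)-h(x-1)=\eta(x)$, extended to $\R$ by linear interpolation. Its value $h_t(x)$ at time $t$ drops by one at each jump from $x$ to $x+1$ and rises by one at each jump from $x+1$ to $x$. Let $v(\lambda)=\gamma(1-2\lambda)$ and $v=v(\rho)$. Let $T\to\infty$ along any sequence, and put
\begin{gather*}
a=\chi^{2/3}(\gamma T)^{1/3},\qquad b=2\chi^{1/3}(\gamma T)^{2/3},\\
H_s[h](x)=\frac{h_{sT}(vsT+bx)-\rho(vsT+bx)+\gamma\chi sT}{a}.
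\end{gather*}
Let $f:\R\to\R\cup\{-\infty\}$ be upper semicontinuous. We call deterministic initial heights $h=h^T$ \emph{admissible with limit $f$} if $H_0[h]\to f$ locally in UC and, for some $C_0$ and all $T,x$,
\begin{equation}\label{adm}
H_0[h](x)\le C_0(1+|x|),\qquad \sup_{|y|\le C_0}H_0[h](y)\ge-C_0 .
\end{equation}
Local UC convergence $f_T\to f$ means that $\limsup f_T(x_T)\le f(x)$ whenever $x_T\to x$, and that for each $x$ there are $x_T\to x$ with $f_T(x_T)\to f(x)$.

For two coupled ASEPs with heights $h,h'$, we count the discrepancies of each sign by
\[
N^\pm_s(x)=\frac1a\int_{vsT}^{vsT+bx}\big(\eta_{sT}(\lceil z\rceil)-\eta'_{sT}(\lceil z\rceil)\big)^{\pm}\,dz .
\]
These functions are continuous and nondecreasing, and
\begin{equation}\label{diff}
N_s^+(x)-N_s^-(x)=(H_s[h]-H_s[h'])(x)-(H_s[h]-H_s[h'])(0).
\end{equation}
We give $C(\R)$ the topology of locally uniform convergence.

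\begin{thm}\label{main}
Let $h,h'$ be admissible with limits $f,f'$, and let $\DD=\hh^f-\hh^{f'}$. Almost surely, every compact interval is a finite union of intervals on which $\DD$ is monotone. Let $d\DD=dV^+-dV^-$ be the Jordan decomposition, with $V^\pm(0)=0$. Then, in distribution in $C(\R)^4$,
\[
\big(H_1[h],H_1[h'],N_1^+,N_1^-\big)\longrightarrow\big(\hh^f,\hh^{f'},V^+,V^-\big).
\]
\end{thm}
\begin{proof}
Tightness is Proposition \ref{tight}, and the first two coordinates converge by Theorem \ref{ach}. By \eqref{diff}, any limit point $(N^+,N^-)$ of the last two satisfies $N^+-N^-=\DD-\DD(0)$. By Proposition \ref{singular}, outside a locally finite set one of $N^+,N^-$ is constant on each interval. This gives piecewise monotonicity. Since $N^\pm$ are continuous, it also shows that $dN^+$ and $dN^-$ are mutually singular. Hence $N^\pm=V^\pm$.
\end{proof}

Convergence of the height functions only controls $N^+_1-N^-_1$. It would allow any number of discrepancies to survive with finely alternating signs. In Theorem \ref{stat}, a window of length $b$ initially contains order $T^{2/3}$ discrepancies, arranged in just this way. Theorem \ref{main} says that, up to $o(T^{1/3})$, only those survive which are forced by the limiting height difference.

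\subsection{Related Literature}
The annihilation of discrepancies is the basis of Liggett's description of the stationary measures \cite{Lig76}. Convergence to $\nu_\rho$ from ergodic initial laws was proved by Mountford \cite{Mou01}. Bahadoran and Mountford \cite{BM06} treated deterministic configurations with a density, by coupling them approximately with a stationary process; see \cite{Agg20} for the stochastic six-vertex model. These works do not identify the order of $\delta(t)$, and we know of no earlier determination of its asymptotics, even for $q=0$.

For two species of independent random walks on $\Z$ which annihilate each other, the density is of order $t^{-1/4}$ \cite{BL91}. The exponent $1/3$ was predicted in \cite{Jan95,IKR95} for a different model, in which two driven species annihilate and exclude their own kind. Unlike the particles in these models, the discrepancies of ASEP do not form a Markov process by themselves.

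For $q=0$ one can use last passage percolation. There, ordered exit points of geodesics imply ordered increments \cite{CP15}. Such comparisons give local agreement with a stationary solution on windows shorter than $t^{2/3}$, see \cite{BBS21,Pim21}. Differences of coupled KPZ fixed points were studied in \cite{BGH21}, and their relation to the second class particle of TASEP in \cite{RV21}.

Our main external input is the convergence of coupled ASEPs to coupled KPZ fixed points, due to Aggarwal, Corwin and Hegde \cite{ACH24}. In Section \ref{secover} we derive a substitute for the exit point comparison which holds for $q>0$. It uses a bound on overtaking, obtained by deleting particles and viewing the remaining ones as a censored ASEP. We take this reduction from \cite[Section 5]{HN25}; it goes back to \cite{BBHM05}, and a single-particle version is in \cite{BS09}. Theorem \ref{main} is proved in Section \ref{secmain}. The tail bound is proved in Section \ref{sectail}, where we use the exponential identity of Rains \cite{Rai00} in the manner of \cite{EJS23}. That method was brought to ASEP in \cite{LS23}.

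\section{Preliminaries}
Each edge $(x,x+1)$ carries two Poisson clocks, a right clock of rate $p$ and a left clock of rate $q$, and all clocks are independent. A right ring replaces $(1,0)$ on the edge by $(0,1)$, and a left ring does the reverse. On heights, they act by
\begin{equation}\label{maps}
\begin{aligned}
h(x)&\mapsto\max\{h(x-1),h(x+1)-1\},\\
h(x)&\mapsto\min\{h(x-1)+1,h(x+1)\},
\end{aligned}
\end{equation}
respectively. Both maps are monotone, so an inequality $h\le h'$ is preserved in time. Call an edge \emph{silent} if its clocks do not ring in the time interval under consideration. Almost surely there are silent edges arbitrarily far in both directions. Between two of them there are finitely many rings, so we may argue by induction over rings.

All processes below use the same clocks, and initial data are independent of the clocks. Let $(U_x)_{x\in\Z}$ be i.i.d.\ uniform on $(0,1)$ and independent of everything else. For $\lambda\in\R$ let $\xi^\lambda(x)=\mathbf 1_{\{U_x\le\lambda\}}$, with height function $h^\lambda$ normalized by $h^\lambda_0(0)=0$. The map $\eta\mapsto1-\eta(1-\cdot)$ preserves the coupled dynamics; we call this \emph{particle-hole symmetry}. The letters $c,C$ denote positive constants which may change from line to line.

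\subsection{Discrepancies and cut configurations}\label{secdis}
A ring on an edge acts on the discrepancies of a pair as follows. If the edge holds none, none is created. If it holds one, that discrepancy stays or moves to the other site. If it holds two of equal sign, nothing changes. If it holds two of opposite sign, both vanish. Thus each discrepancy present at time $t$ has its own trajectory on $[0,t]$, these trajectories keep their order, and an inequality $\eta\le\eta'$ is preserved.

For $y\in\Z$ we define two \emph{cuts} of $\eta$. In $\eta^{y,-}$ all sites $>y$ are emptied, and in $\eta^{y,+}$ all sites $\le y$ are filled. We give them the heights
\[
h^{y,-}(x)=h(x\wedge y),\qquad h^{y,+}(x)=h(x\vee y)-(y-x)^+ .
\]
Both are at most $h$, and both depend monotonically on $h$. We set
\[
R^\eta_t(y)=\sup\{x:\eta^{y,+}_t(x)>\eta_t(x)\},\qquad L^\eta_t(y)=\inf\{x:\eta^{y,-}_t(x)<\eta_t(x)\},
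\]
where $\sup\emptyset=-\infty$ and $\inf\emptyset=\infty$.

\subsection{Convergence to the KPZ fixed point}\label{seckpz}
\begin{thm}[Special case of Theorem 2.9 of \cite{ACH24}]\label{ach}
Let $h^1,\dots,h^k$ be admissible with limits $f_1,\dots,f_k$, and let $s>0$. Under the basic coupling, $(H_s[h^i])_{i\le k}$ converges to $(\hh_s^{f_i})_{i\le k}$ in the sense of joint finite-dimensional distributions.
\end{thm}

Our heights are the negatives of those in \cite{ACH24}. We use two consequences.

First, let $h$ be admissible with $H_0[h]\to f$ in $C(\R)$, and let $y\in\R$. Then $h^{\lfloor by\rfloor,-}$ is admissible, with limit equal to $f$ on $(-\infty,y]$ and to $-\infty$ elsewhere. The same holds for $h^{\lfloor by\rfloor,+}$ and $[y,\infty)$. So Theorem \ref{ach} applies jointly to $h$ and its cuts.

Second, suppose that the initial heights are random, that the $H_0[h^i]$ converge jointly in law in $C(\R)$, and that the variables $\sup_x H_0[h^i](x)/(1+|x|)$ are tight. Along subsequences, Skorokhod's representation makes them almost surely admissible. Conditioning on them, we obtain Theorem \ref{ach} for these heights and their cuts, jointly with the initial profiles, and with $\LL$ independent of the $f_i$. Theorem \ref{main} extends to such initial data in the same way.

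\subsection{Maximizers in the directed landscape}
We need the following properties of $\LL$, for fixed $s>0$.
\begin{itemize}
\item[(L1)] $\LL$ is continuous, its law is invariant under spatial shifts, and $\LL(y,0;x,s)/|y|\to-\infty$ as $|y|\to\infty$. It satisfies the reverse triangle inequality. Almost surely, any two points $(y,0),(x,s)$ are joined by a geodesic, that is, a continuous path along which $\LL$ is additive \cite{DOV22}.
\item[(L2)] For fixed $x$, the increments of $y\mapsto\LL(y,0;x,s)$ on a compact interval are absolutely continuous with respect to those of $B$ \cite{CH14}.
\item[(L3)] Let $I,J$ be intervals of length $\varepsilon$ in a fixed compact set. The probability that there are three pairwise disjoint geodesics from $I\times\{0\}$ to $J\times\{s\}$ is at most $\varepsilon^{4-o(1)}$ as $\varepsilon\to0$, uniformly in $I,J$ \cite[Theorem 1.16]{BGH22}.
\end{itemize}

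\begin{prop}\label{exit}
Let $g\in C(\R)$ satisfy $g(y)\le C(1+|y|)$. Almost surely, for every $x\in\Q$ the function $g+\LL(\cdot,0;x,s)$ has a unique maximizer $Z(x)$. The map $Z$ is nondecreasing and takes finitely many values on each bounded subset of $\Q$.
\end{prop}
\begin{proof}
Maximizers exist by (L1). The maxima of $g+B$ over two disjoint compact intervals differ almost surely, because their difference contains the independent Gaussian increment of $B$ across the gap. Applying this to intervals with rational endpoints and using (L2) gives uniqueness.

For $x\in\Q$ choose a geodesic $\pi_x$ from $(Z(x),0)$ to $(x,s)$. If $\pi_x$ and $\pi_{x'}$ meet, then exchanging their initial parts gives
\[
g(Z(x'))+\LL(Z(x'),0;x,s)+g(Z(x))+\LL(Z(x),0;x',s)\ge\hh^g_s(x)+\hh^g_s(x').
\]
So $Z(x')$ is a maximizer for $x$, and $Z(x)=Z(x')$. Hence geodesics with different values of $Z$ are disjoint. In particular $Z$ is nondecreasing, and therefore locally bounded.

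Cover $[-M,M]$ by $O(1/\varepsilon)$ intervals of length $\varepsilon$. By (L3), with probability at least $1-\varepsilon^{2-o(1)}$ no pair of them is joined by three disjoint geodesics. Letting $\varepsilon\to0$, almost surely every family of disjoint geodesics from $[-M,M]\times\{0\}$ to $[-M,M]\times\{s\}$ is finite. This proves the last claim.
\end{proof}

\section{Proof of Theorems \ref{stat}, \ref{flat}, \ref{seg}}\label{secapp}
In this section the pair $(\eta_0,\eta_0')$ is translation invariant. We write $S_k=\sum_{x=1}^k(\eta_0(x)-\rho)$, define $S'_k$ likewise, and assume that
\begin{equation}\label{mom}
\E\big[S_k^4+(S_k')^4\big]\le Ck^2,\qquad k\ge1 .
\end{equation}
By the maximal inequality of \cite{Mor76}, this implies
\begin{equation}\label{maxmom}
\E\max_{j\le k}\big[S_j^4+(S'_j)^4\big]\le Ck^2 .
\end{equation}
The following tail bound is proved in Section \ref{sectail}.

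\begin{prop}\label{tail}
Under \eqref{mom}, for all $t,K\ge1$,
\[
\Pb\Big(\sum_{0<x\le4t^{2/3}}|\eta_t(x)-\eta'_t(x)|>Kt^{1/3}\Big)\le CK^{-3}.
\]
\end{prop}

\begin{thm}\label{general}
Assume \eqref{mom}. Assume also that $(2/(\chi k))^{1/2}(S_{\lfloor kx\rfloor},S'_{\lfloor kx\rfloor})_{x\ge0}$ converges in law, locally uniformly, to a centered and possibly degenerate planar Brownian motion $(f,f')$. Extend $(f,f')$ to a two-sided one. Then
\[
\lim_{t\to\infty}t^{1/3}\delta(t)=(\chi/\gamma)^{1/3}\kappa(f,f')<\infty .
\]
The limit is zero if and only if $f=f'$ almost surely.
\end{thm}
\begin{proof}
Normalize $h_0(0)=h'_0(0)=0$. Since $a^2=\chi b/2$, translation invariance gives $(H_0[h],H_0[h'])\to(f,f')$ in law in $C(\R)^2$. By \eqref{maxmom},
\[
\Pb\Big(\max_{|x|\le2^j}|H_0[h](x)|>M2^j\Big)\le CM^{-4}4^{-j},\qquad j\ge0,
\]
for large $T$, and likewise for $h'$. Summing over $j$ shows that the growth constants are tight. So Theorem \ref{main} applies, as explained in Section \ref{seckpz}.

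For fixed $x>0$, the variables $N_1^+(x)+N_1^-(x)$ are uniformly integrable, by Proposition \ref{tail} applied to finitely many translates of its window. Therefore
\[
\frac ba\,\delta(T)=\E\big[N_1^+(1)+N_1^-(1)\big]\longrightarrow\E\big[V^+(1)+V^-(1)\big]=2\kappa(f,f')<\infty .
\]
Since $b/a=2(\gamma T/\chi)^{1/3}$, this is the claimed limit.

If $f=f'$, then $\DD=0$ and $\kappa(f,f')=0$. Conversely, by shift invariance $\DD$ has stationary increments, and
\begin{equation}\label{shift}
\text{the law of }\DD(x)-(f-f')(x)\text{ does not depend on }x.
\end{equation}
If $\kappa(f,f')=0$, then $\DD$ is almost surely constant. By \eqref{shift} the family $((f-f')(x))_{x\in\R}$ is then tight. For a Brownian motion this forces $f=f'$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{stat} and \ref{flat}]
Theorem \ref{stat} is the case $(f,f')=(B,B')$. In Theorem \ref{flat}, shift the pair by an independent amount which is uniform over a common period. This makes the pair translation invariant and leaves $\delta(t)$ unchanged. A periodic configuration of density $\rho$ has bounded sums $S_k$. So Theorem \ref{general} applies with $(f,f')=(0,B)$ and $(0,0)$, respectively.
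\end{proof}

\begin{proof}[Proof of Theorem \ref{seg}]
Call the ratio in the theorem $\Psi_t(w)$. Its denominator is $w\delta(t)$, and its numerator is subadditive in $w$ and at most $w\delta(t)$. Division with remainder gives
\begin{equation}\label{sub}
\Psi_t(w')\le\Psi_t(w)+w/w',\qquad w\le w'.
\end{equation}
Write $\kappa=\kappa(B,B')$. The convergence and uniform integrability in the proof of Theorem \ref{general} show that, for $x>0$,
\[
\Psi_T(\lfloor bx\rfloor)\longrightarrow\psi(x):=\frac{\E|\DD(x)-\DD(0)|}{2\kappa x}.
\]
By \eqref{sub}, we have $\liminf\Psi_T(w)\ge\psi(x)$ if $w/b\to0$, and $\limsup\Psi_T(w)\le\psi(x)$ if $w/b\to\infty$.

Since $\DD$ is continuous, its variation sums along the dyadic partitions of $[0,1]$ increase to its total variation. By stationarity of increments, $\psi(2^{-k})\to1$. By \eqref{shift}, $|\DD(k)-\DD(0)|/k\to0$ in probability. These variables are dominated by averages of the identically distributed, integrable variables $\mathrm{TV}_{[j,j+1]}(\DD)$, so they are uniformly integrable. Hence $\psi(k)\to0$.
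\end{proof}

\section{Bounds on overtaking particles and discrepancies}\label{secover}
In this section we locate individual discrepancies by means of height functions.

Let $\zeta\le\eta\le\omega$ be three configurations. At time $t$, call $x$ an \emph{$A$-site} if $\eta_t(x)<\omega_t(x)$, and a \emph{$B$-site} if $\zeta_t(x)<\eta_t(x)$. Suppose that for some $y$, initially all $A$-sites are $\le y$ and all $B$-sites are $>y$. Normalize the three initial heights to agree at $y$. Comparing them at distant silent edges gives
\begin{equation}\label{count}
\begin{aligned}
h^\eta_t(x)-h^\zeta_t(x)&=\#\{B\text{-sites}\le x\},\\
h^\eta_t(x)-h^\omega_t(x)&=\#\{A\text{-sites}>x\}.
\end{aligned}
\end{equation}
Let $W_t$ be the number of pairs $x<x'$ such that $x$ is a $B$-site and $x'$ is an $A$-site at time $t$.

\begin{prop}\label{over}
For all $t,k\ge0$ we have $\Pb(W_t\ge k)\le Ce^{-ck}$, with constants depending only on $p$.
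\end{prop}
\begin{proof}
Label the discrepancies of $(\omega,\zeta)$ from left to right by consecutive integers. Reading off their types gives a word $\sigma_t$ in the letters $A,B$, with $W_t$ inversions. A ring on an edge holding at most one labelled discrepancy leaves the word unchanged. A ring on an edge holding two leaves $(\omega,\zeta)$ unchanged; a right ring turns $BA$ into $AB$, and a left ring turns $AB$ into $BA$.

We can therefore realize the process by first running $(\omega,\zeta)$, and then updating the word with independent clocks of rates $p,q$ attached to the pairs of labels $(i,i+1)$. Such a pair is active only while the two discrepancies are neighbours. Given $(\omega,\zeta)$, the word is thus an ASEP with a deterministic censoring schedule.

Let $\pi(\sigma)=(q/p)^{\mathrm{inv}(\sigma)}$, with $0^0=1$, on the words obtained from $\sigma_0$ by finitely many swaps. This measure is reversible for the dynamics of each pair of labels, and it dominates the point mass at $\sigma_0$. If only finitely many pairs are ever active, the schedule has finitely many pieces, each of which preserves $\pi$. Then
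\[
\Pb(\sigma_t=\sigma\mid\omega,\zeta)\le\pi(\sigma).
\]
The general case follows by freezing the pairs with $|i|>m$ and letting $m\to\infty$, since almost surely only finitely many letters change by time $t$. The number of words with $j$ inversions is at most the number of partitions of $j$, which is at most $e^{C\sqrt j}$. Summing over $j\ge k$ finishes the proof.
\end{proof}

\begin{cor}\label{cut}
For each $\eta,y,t$ there is a random variable $W$ with $\Pb(W\ge k)\le Ce^{-ck}$ such that, for all $x\in\Z$,
\begin{align*}
h_t(x)-h^{y,-}_t(x)>W&\ \Longrightarrow\ R^\eta_t(y)\le x,\\
h_t(x)-h^{y,+}_t(x)>W&\ \Longrightarrow\ L^\eta_t(y)>x .
\end{align*}
\end{cor}
\begin{proof}
Take $W=W_t$ for the triple $\eta^{y,-}\le\eta\le\eta^{y,+}$. If $R^\eta_t(y)>x$, there is an $A$-site to the right of $x$, and it forms an inversion with every $B$-site $\le x$. The first claim now follows from \eqref{count}. The second is symmetric.
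\end{proof}

The next statement bounds a discrepancy of a pair in terms of each configuration separately.

\begin{prop}\label{confine}
Let $\eta,\eta'$ be arbitrary, and let $(X_u)_{u\le t}$ be the trajectory of a positive discrepancy of $(\eta,\eta')$ which is present at time $t$. For every $y\in\Z$,
\[
X_0\le y\ \Longrightarrow\ X_t\le R^{\eta'}_t(y),\qquad X_0>y\ \Longrightarrow\ X_t\ge L^\eta_t(y).
\]
\end{prop}
\begin{proof}
By particle-hole symmetry it suffices to prove the first claim. Let $P_u$ be the set of positions at time $u$ of the positive discrepancies which started in $(-\infty,y]$ and are still present. Then
\[
g_u(z)=h'_u(z)-|P_u\cap(z,\infty)|
\]
is a height function of $\eta'_u+\mathbf 1_{P_u}$. Let $\bar h=(h')^{y,+}$. We have $g_0\ge\bar h_0$, and we claim that $g_t\ge\bar h_t$. This suffices, because $\bar h_t(z)=h'_t(z)$ for $z\ge R^{\eta'}_t(y)$ by \eqref{count}, and so $P_t$ has no element beyond such a $z$.

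Consider a ring on the edge $(z,z+1)$, and let $\Theta$ be the corresponding map in \eqref{maps}. Since $\Theta$ is monotone, it is enough to check that $g_{\rm new}\ge\Theta g_{\rm old}$. There are four cases.
\begin{enumerate}
\item The edge holds no element of $P$. Then $P$ is unchanged and $\eta'+\mathbf 1_P=\eta'$ on the edge. So $g_{\rm new}=\Theta g_{\rm old}$.
\item It holds an element of $P$ and no discrepancy outside $P$. Then $\eta'+\mathbf 1_P=\eta$ on the edge before and after the ring. Again $g_{\rm new}=\Theta g_{\rm old}$.
\item It holds an element of $P$ and a positive discrepancy outside $P$. Since order is preserved, the element of $P$ is at $z$. Nothing moves, and $\eta'+\mathbf 1_P$ reads $(1,0)$ on the edge. So $\Theta g_{\rm old}\le g_{\rm old}=g_{\rm new}$.
\item It holds an element of $P$ and a negative discrepancy. Then $\eta'+\mathbf 1_P$ reads $(1,1)$, so $\Theta g_{\rm old}=g_{\rm old}$. The two discrepancies vanish. This leaves $g$ unchanged on $[z+1,\infty)$ and raises it by one on $(-\infty,z-1]$. Finally $g_{\rm new}(z)\ge g_{\rm new}(z+1)-1=g_{\rm old}(z)$.\qedhere
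\end{enumerate}
\end{proof}

\section{Proof of the main Theorem}\label{secmain}
In this section $h,h'$ are admissible with limits $f,f'$ and configurations $\eta,\eta'$. Rounding a position to an integer changes rescaled heights and counts by $O(1/a)$, which is negligible. We first use the time interval $[0,T/2]$ to reduce the number of discrepancies to order $T^{1/3}$ per window. We then show that during $[T/2,T]$ their signs separate.

\subsection{Tightness}
For $K>0$ write $\xi^\pm=\xi^{\rho\pm Ka/b}$, with heights $h^\pm$. By stationarity, for each $s\ge0$ the process
\[
Y^\pm_s(x)=H_s[h^\pm](x)-H_s[h^\pm](0)\mp Kx
\]
is a rescaled centered random walk. It converges in law to $B$. By Kolmogorov's inequality on dyadic intervals,
\begin{equation}\label{walk}
\sup_x\big(|Y^\pm_s(x)|-|x|\big)\quad\text{is tight as }T\to\infty.
\end{equation}
In particular, Section \ref{seckpz} applies to $h^\pm$.

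\begin{prop}\label{sandwich}
Let $s,M,\varepsilon>0$ and $x_\pm=\lfloor vsT\pm bM\rfloor$. For all large $K$,
\[
\liminf_{T\to\infty}\Pb\big(\xi^-_{sT}\le\eta_{sT}\le\xi^+_{sT}\text{ on }(x_-,x_+]\big)\ge1-\varepsilon .
\]
\end{prop}
\begin{proof}
Let $y\in\R$ and $w=\lfloor by\rfloor$. By Proposition \ref{confine}, the pair $(\eta,\xi^+)$ has no positive discrepancy in $(x_-,x_+]$ at time $sT$ if
\begin{equation}\label{two}
L^\eta_{sT}(w)>x_+\qquad\text{and}\qquad R^{\xi^+}_{sT}(w)\le x_- .
\end{equation}
For large $T$, $\hat h(z)=\lceil\rho z+aC_0(1+|z|/b)\rceil$ is a height function, and $h\le\hat h$ by \eqref{adm}. Hence $h^{w,+}\le\hat h^{w,+}$ at all times. We apply Theorem \ref{ach} to $h$ and $\hat h^{w,+}$, and then Corollary \ref{cut}, in which $W/a\to0$ in probability. The first event in \eqref{two} thus has limiting probability at least
\[
\Pb\Big(\hh^f_s(M)>\sup_{z\ge y}\{C_0(1+|z|)+\LL(z,0;M,s)\}\Big).
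\]
By (L1) this exceeds $1-\varepsilon/4$ for some large $y$, which we fix.

In the same way, the second event in \eqref{two} has limiting probability at least the probability that all maximizers of $z\mapsto B(z)+Kz+\LL(z,0;-M,s)$ exceed $y$. Comparing the value at $y+1$ with the supremum over $z\le y$, we see that this tends to $1$ as $K\to\infty$.

The lower bound follows likewise from $R^\eta_{sT}(w)\le x_-$ and $L^{\xi^-}_{sT}(w)>x_+$. Here one first takes $y$ very negative and then $K$ large.
\end{proof}

\begin{prop}\label{tight}
For each $s>0$, the processes $H_s[h],H_s[h'],N_s^+,N_s^-$ are tight in $C(\R)$. The variables $\sup_xH_s[h](x)/(1+|x|)$ are tight, and likewise for $h'$.
\end{prop}
\begin{proof}
The values at $0$ are tight by Theorem \ref{ach}. Suppose that the event of Proposition \ref{sandwich} holds for both $\eta$ and $\eta'$. Inside the window, the increments of $H_s[h]$ and $H_s[h']$ then lie between those of $H_s[h^-]$ and $H_s[h^+]$. The increments of $N_s^\pm$ are at most those of $H_s[h^+]-H_s[h^-]$. Since $Y_s^\pm$ are tight in $C(\R)$, this gives the required moduli of continuity.

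For the second claim take $K=C_0+1$. Let $\tilde\eta$ equal $\xi^-$ on $(-\infty,0]$ and $\xi^+$ on $[1,\infty)$, with height $\tilde h=\max\{h^-,h^+\}$ at time $0$. By \eqref{adm} and \eqref{walk}, we have $h\le\tilde h+k_T$ at time $0$, for random integers $k_T\ge0$ with $k_T/a$ tight. This inequality persists in time.

Now consider the triple $\xi^-\le\tilde\eta\le\xi^+$. The product of the two counts in \eqref{count} is at most $W_t$, and hence so is their minimum. Therefore
\[
H_s[h]\le\max\{H_s[h^-],H_s[h^+]\}+(k_T+W_{sT}+1)/a .
\]
The claim follows from Proposition \ref{over}, from \eqref{walk}, and from the tightness of $H_s[h^\pm](0)$.
\end{proof}

\subsection{Identification of the limit}
\begin{prop}\label{singular}
Let $(N^+,N^-)$ be a limit point in law of $(N_1^+,N_1^-)$. Almost surely there is a locally finite set $\mathcal S\subset\R$ such that, on each component of $\R\setminus\mathcal S$, at least one of $N^+,N^-$ is constant.
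\end{prop}
\begin{proof}
We restart at time $T/2$. Let $m=\lfloor vT/2\rfloor$, and set
\[
\bar h(z)=h_{T/2}(z+m)-\lfloor\rho m-\gamma\chi T/2\rfloor .
\]
Define $\bar h'$ likewise, and let $\bar\eta,\bar\eta'$ be the corresponding configurations. They evolve with the shifted clocks after time $T/2$, of which they are independent. Up to uniform errors $O(1/a)$, we have $H_0[\bar h]=H_{1/2}[h]$ and $H_{1/2}[\bar h]=H_1[h]$.

By Proposition \ref{tight}, we may pass to a subsequence along which $(H_0[\bar h],H_0[\bar h'],N^\pm_{1/2},N_1^\pm)$ converges in law to continuous processes $(g,g',\bar N^\pm,N^\pm)$. By the same proposition, Section \ref{seckpz} applies to $\bar h,\bar h'$ and their cuts. For rational $x,y$, the gaps
\[
G_\pm(x,y)=H_{1/2}[\bar h](x)-H_{1/2}[\bar h^{\lfloor by\rfloor,\pm}](x)
\]
therefore converge, jointly with the initial profiles, to
\[
\mathfrak G_\pm(x,y)=\hh^g_{1/2}(x)-\sup_{\pm(z-y)\ge0}\{g(z)+\LL(z,0;x,\tfrac12)\}.
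\]
Here $\LL$ is a directed landscape independent of $(g,g')$. The gaps $G'_\pm$ of $\bar h'$ converge jointly with these to $\mathfrak G'_\pm$, defined with $g'$ and the same $\LL$. Passing to a further subsequence and enlarging the probability space, we may assume that all these countably many limits hold jointly.

Let $Z,Z'$ be the maximizers given by Proposition \ref{exit} for $g,g'$ and $s=1/2$. Then $\mathfrak G'_-(x,y)>0$ if $y<Z'(x)$, and $\mathfrak G_+(x,y)>0$ if $y>Z(x)$.

Fix rationals $x_1<x_2$ and $y_1,y_2$, and let $\varepsilon>0$. Put $X_i=\lfloor vT/2+bx_i\rfloor$ and $w_i=\lfloor by_i\rfloor$. Suppose that $G'_-(x_1,y_1)>\varepsilon$ and $G_+(x_2,y_2)>\varepsilon$. By Corollary \ref{cut}, outside an event of vanishing probability we then have
\[
R^{\bar\eta'}_{T/2}(w_1)\le X_1,\qquad L^{\bar\eta}_{T/2}(w_2)>X_2 .
\]
By Proposition \ref{confine}, every positive discrepancy of the restarted pair which ends in $(X_1,X_2]$ has then started in $(w_1,w_2]$. So the probability of the three strict inequalities
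\begin{gather*}
G'_-(x_1,y_1)>\varepsilon,\qquad G_+(x_2,y_2)>\varepsilon,\\
N_1^+(x_2)-N_1^+(x_1)>\big(N^+_{1/2}(y_2)-N^+_{1/2}(y_1)\big)^++\varepsilon
\end{gather*}
holding together tends to zero. They define an open set, so it has probability zero in the limit. Thus, almost surely, for all rationals $x_1<x_2$, $y_1<Z'(x_1)$ and $y_2>Z(x_2)$,
\[
N^+(x_2)-N^+(x_1)\le\big(\bar N^+(y_2)-\bar N^+(y_1)\big)^+ .
\]
Since $\bar N^+$ is continuous, it follows that
\begin{equation}\label{key}
N^+(x_2)-N^+(x_1)\le\big(\bar N^+(Z(x_2))-\bar N^+(Z'(x_1))\big)^+ .
\end{equation}

By Proposition \ref{exit} there is a locally finite set $\mathcal S$ such that, for each component $J$ of $\R\setminus\mathcal S$, the maps $Z,Z'$ take constant values $z,z'$ on $J\cap\Q$. If $z\le z'$, the right side of \eqref{key} vanishes for $x_1,x_2\in J$, and so $N^+$ is constant on $J$. If $z\ge z'$, the same argument with $h,h'$ exchanged shows that $N^-$ is constant on $J$.
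\end{proof}

\section{Proof of the tail bound}\label{sectail}
It remains to prove Proposition \ref{tail}. We do so through a quantitative form of Proposition \ref{sandwich}. This section does not use Theorem \ref{ach}.

\subsection{Cuts of stationary configurations}
Write $\lambda(\varphi)=e^\varphi/(1+e^\varphi)$. For fixed $x\in\Z$ and $t\ge0$, set
\[
F(\varphi)=x\log(1+e^\varphi)-\gamma t\lambda(\varphi).
\]
The following is the ASEP form of the identity of \cite{Rai00,EJS23}; compare \cite{LS23}. We include a proof.

\begin{prop}\label{rains}
Let $\nu$ be the product measure with density $\alpha=\lambda(\varphi)$ on $(-\infty,0]$ and $\beta=\lambda(\varphi')$ on $[1,\infty)$. If $\eta_0\sim\nu$ and $h_0(0)=0$, then
\[
\E\,e^{(\varphi-\varphi')h_t(x)}=e^{F(\varphi)-F(\varphi')}.
\]
\end{prop}
\begin{proof}
Let $z=e^{\varphi'-\varphi}$, and let $\mathcal G$ be the generator of the semigroup $u\mapsto\E_\eta[z^{-h_t(0)}u(\eta_t)]$. It is the ASEP generator, with the gain terms of right and left jumps across $(0,1)$ multiplied by $z$ and $z^{-1}$. This is a bounded perturbation, so local functions form a core.

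The two factors cancel the change in $\nu$ caused by a swap on $(0,1)$. Hence for every $j$, including $j=0$, the part $\mathcal G_j$ belonging to the edge $(j,j+1)$ satisfies
\[
\int\mathcal G_ju\,d\nu=\gamma\int u(\eta)\,(\eta(j+1)-\eta(j))\,d\nu .
\]
For local $u$, summing over a large interval gives $\int\mathcal Gu\,d\nu=\gamma(\beta-\alpha)\int u\,d\nu$. Therefore
\[
\E\big[z^{-h_t(0)}u(\eta_t)\big]=e^{\gamma(\beta-\alpha)t}\int u\,d\nu .
\]
Take $u=z^{-(h(x)-h(0))}$. For either sign of $x$, its integral is $((1-\beta)/(1-\alpha))^x$, and the claim follows.
\end{proof}

\begin{prop}\label{speed}
Uniformly over $\lambda$ in a compact subset of $(0,1)$, for $t\ge1$, $r\ge0$ and $y\in\Z$, each of the events
\[
R^{\xi^\lambda}_t(y)>y+v(\lambda)t+r,\qquad L^{\xi^\lambda}_t(y)<y+1+v(\lambda)t-r
\]
has probability at most $C\exp(-crt^{-2/3})$.
\end{prop}
\begin{proof}
By symmetry it suffices to treat the first event with $y=0$. We may assume $r\ge4t^{2/3}$. Let $x=\lfloor v(\lambda)t+r\rfloor$ and $\theta=t^{-1/3}$. Write $\lambda=\lambda(\varphi)$ and $\lambda_i=\lambda(\varphi-i\theta)$.

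From the variables $U_j$ build configurations $\zeta,\eta,\omega$ whose densities on $(-\infty,0]$ and $[1,\infty)$ are $(\lambda_1,\lambda_2)$, $(\lambda_1,\lambda)$ and $(1,\lambda)$, respectively. Then $\zeta\le\eta\le\xi^\lambda\le\omega=(\xi^\lambda)^{0,+}$. If $R^{\xi^\lambda}_t(0)>x$, the triple $\zeta\le\eta\le\omega$ has an $A$-site to the right of $x$. By \eqref{count}, this implies
\[
W_t\ge\Delta:=h^\eta_t(x)-h^\zeta_t(x).
\]
By the Cauchy--Schwarz inequality and Proposition \ref{rains},
\[
\E e^{-\theta\Delta/2}\le\big(\E e^{-\theta h^\eta_t(x)}\,\E e^{\theta h^\zeta_t(x)}\big)^{1/2}
=e^{-[F(\varphi)-2F(\varphi-\theta)+F(\varphi-2\theta)]/2}.
\]
At a point of $[\varphi-2\theta,\varphi]$ with density $\tilde\lambda$, we have $|\tilde\lambda-\lambda|\le\theta/2$, and so
\[
F''=\tilde\lambda(1-\tilde\lambda)\big(x-v(\tilde\lambda)t\big)\ge c\,(r-1-t^{2/3})\ge cr/2 .
\]
Thus $\E e^{-\theta\Delta/2}\le e^{-c_1\theta^2r}$ for some $c_1>0$. Markov's inequality gives $\Pb(\Delta\le c_1\theta r)\le e^{-c_1\theta^2r/2}$. Proposition \ref{over} gives $\Pb(W_t\ge c_1\theta r)\le Ce^{-c\theta r}\le Ce^{-c\theta^2r}$. Adding the two bounds finishes the proof.
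\end{proof}

\subsection{Increments of the height difference}
The next bound rests on a discrete form of Sturm's principle: the dynamics creates no new oscillations of $h_t-h'_t$.

\begin{prop}\label{incr}
Let the pair $(\eta_0,\eta'_0)$ be translation invariant and satisfy \eqref{mom}, and put $d_t=h_t-h'_t$. For all $t\ge0$, $m\ge1$ and integers $r\ge1$,
\[
\Pb\big(d_t(r)-d_t(0)\ge m\big)\le Cr/m^2 .
\]
\end{prop}
\begin{proof}
By the rules of Section \ref{secdis}, a ring on $(x,x+1)$ replaces $d(x)$ by one of $d(x-1),d(x),d(x+1)$. In other words, it composes $d$ with a nondecreasing map that fixes all points other than $x$. So if the edges $(x_1,x_1+1)$ and $(x_2,x_2+1)$ are silent up to time $t$, then $d_t=d_0\circ\phi$ on $\{x_1,\dots,x_2\}$, for a nondecreasing map $\phi$ of this set into itself.

Consider the intervals $(jr,(j+1)r]$, $0\le j<M$, on which $d_t$ increases by at least $m$. Discard those which do not lie between the first and last silent edge in $[0,Mr]$. The expected number discarded is bounded as $M\to\infty$. Applying $\phi$ to the endpoints of the others, we get equally many disjoint intervals in $(0,Mr]$ on which $d_0$ increases by at least $m$.

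At most $Mr/m^2$ of these are longer than $m^2$. An interval with length in $(2^{i-1},2^i]$ lies in a window $[k2^i,(k+2)2^i]$ with $0\le k\le Mr2^{-i}$, and each window contains at most four such intervals. On such a window $d_0$ oscillates by at least $m$. By \eqref{maxmom}, this has probability at most $C4^i/m^4$. Hence, as $M\to\infty$,
\begin{align*}
M\,\Pb\big(d_t(r)-d_t(0)\ge m\big)&\le\frac{Mr}{m^2}+C\sum_{i\ge0:\,2^{i-1}<m^2}\frac{Mr}{2^i}\,\frac{4^i}{m^4}+O(1)\\
&\le\frac{CMr}{m^2}+O(1).
\end{align*}
Dividing by $M$ gives the claim.
\end{proof}

\subsection{Proof of Proposition \ref{tail}}
Let $n=t^{1/3}$ and $I=(0,4n^2]$. We claim that
\begin{equation}\label{claim}
\Pb\big(\eta_t(x)>\xi_t^{\rho+K/n}(x)\text{ for some }x\in I\big)\le CK^{-3},\qquad K\ge1 .
\end{equation}
The probability is nonincreasing in $K$ and vanishes for $K\ge(1-\rho)n$. Enlarging $C$, we may therefore assume $K_0\le K\le(1-\rho)n/2$, for a large constant $K_0$. Put
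\[
\lambda=\rho+\frac K{2n},\quad\lambda'=\rho+\frac Kn,\quad r=\Big\lfloor\frac{\gamma Kn^2}4\Big\rfloor,\quad y=\lfloor-v(\lambda')t\rfloor-r,\quad m=\frac{rK}{4n}.
\]
For large $K_0$ we have $I\subset(0,r]$, $r\ge\gamma Kn^2/5$ and $m\ge1$. Also $(v(\lambda)-v(\lambda'))t=\gamma Kn^2\ge4r$. By Proposition \ref{speed}, with probability at least $1-Ce^{-cK}$,
\begin{equation}\label{good}
R_t^{\xi^{\lambda'}}(y)\le0,\qquad L_t^{\xi^\lambda}(y)>2r .
\end{equation}

Suppose that \eqref{good} and the event in \eqref{claim} both occur. We show that
\begin{equation}\label{oleinik}
\eta_t\ge\xi^\lambda_t\quad\text{on }(r,2r].
\end{equation}
This is a microscopic analogue of Oleinik's one-sided estimate for Burgers' equation. By assumption, $(\eta,\xi^{\lambda'})$ has a positive discrepancy $X$ with $X_t\in(0,r]$. If \eqref{oleinik} fails, then $(\xi^\lambda,\eta)$ has a positive discrepancy $X'$ with $X'_t\in(r,2r]$. Proposition \ref{confine} and \eqref{good} give $X'_0\le y<X_0$, so $X$ and $X'$ have exchanged their order.

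At all times, however, the triple $(\eta,\xi^\lambda,\xi^{\lambda'})$ equals $(1,0,0)$ at $X$ and $(0,1,1)$ at $X'$. So the two never share a site. If they are neighbours, a ring on the edge between them destroys both. Hence they cannot exchange their order, and \eqref{oleinik} follows.

By stationarity and Hoeffding's inequality, applied to each process separately,
\[
\sum_{r<x\le2r}\big(\xi_t^\lambda(x)-\xi_t^\rho(x)\big)\ge m
\]
with probability at least $1-2e^{-cK^3}$. Together with \eqref{oleinik}, this inequality makes $h_t-h^\rho_t$ increase by at least $m$ on $(r,2r]$. By Proposition \ref{incr} for the pair $(\eta_0,\xi^\rho)$, the probability in \eqref{claim} is therefore at most
\[
Ce^{-cK}+2e^{-cK^3}+\frac{Cr}{m^2}\le CK^{-3}.
\]

The bound \eqref{claim} also holds for $\eta'$. By particle-hole symmetry, the corresponding bounds from below hold as well. So with probability at least $1-CK^{-3}$, both $\eta_t$ and $\eta_t'$ lie between $\xi_t^{\rho-K/n}$ and $\xi_t^{\rho+K/n}$ on $I$. In that case
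\[
\sum_{x\in I}|\eta_t(x)-\eta'_t(x)|\le\sum_{x\in I}\big(\xi_t^{\rho+K/n}(x)-\xi_t^{\rho-K/n}(x)\big).
\]
The right side has mean at most $8Kn$. By Hoeffding's inequality, it exceeds $10Kn$ with probability at most $2e^{-K^2/2}$. Replacing $K$ by $K/10$ and enlarging $C$ completes the proof.\qed

\end{document}
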